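# Mazur's principle for $GL_n$ over $\mathbb Q$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a level lowering theorem for the mod $l$ cohomology of congruence subgroups of $GL_n(\mathbb Z)$, for every $n\ge3$. For an irreducible generic Galois representation satisfying a multiplicity one condition at $p$, the parahoric levels at $p$ in which it occurs are exactly those allowed by its monodromy. We assume no self-duality, no lift to characteristic zero and no local condition at $l$.

## Introduction

Serre's conjecture predicts that the optimal level of a mod $l$ eigenform can be read from the ramification of its Galois representation. The first general result of this kind is due to Mazur.

**Theorem (Mazur's principle, [Ri, Theorem 6.1]).** *Let $\bar r$ be an irreducible mod $l$ representation arising in level $\Gamma_0(Np)$, with $p\nmid Nl$ and $p\not\equiv1 \pmod l$. If $\bar r$ is unramified at $p$, it arises in level $\Gamma_0(N)$.*

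Scholze [Sc] attached Galois representations to the eigenclasses in the mod $l$ cohomology of congruence subgroups of $GL_n(\mathbb Z)$. The conjectures of [AS] and [ADP] predict that the same principle holds for them. For $n\ge3$, however, the locally symmetric spaces are not algebraic, so there is no special fibre at $p$ to study.

Earlier work in higher dimension therefore changes the group. Boyer [Bo] uses the Shimura varieties of Kottwitz–Harris–Taylor, and lowers a parahoric level at the cost of an auxiliary place. Helm [Hel] and van Hoften [vH] treat $U(2,1)$ and $GSp_4$. Automorphy lifting lowers the level of polarized representations, under conditions at $l$ [Ge], [BLGGT]. For torsion classes of $GL_n$ over CM fields, Hevesi [Hev] proves local-global compatibility up to semisimplification, which does not see the monodromy. We know of no earlier level lowering theorem for $GL_n/\mathbb Q$ with $n\geq3$.

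The aim of this paper is to treat $GL_n/\mathbb Q$ itself. The full statement is Theorem 1.3.1, which follows [Bo] in measuring monodromy by a partition. Here is its simplest case.

**Theorem.** *Let $n\ge3$, $l>2n+1$ and $l\nmid|GL_n(\mathbb F_p)|$. Let $\bar r$ be irreducible, generic, and attached to a mod $l$ eigenclass of parahoric level at $p$. Suppose that $\bar r$ is unramified at $p$, and that Frobenius has distinct eigenvalues on $\bar r$, and on $\wedge^2\bar r$ if $n$ is even. Then $p$ can be removed from the level, without changing the weight or the rest of the level.*

As in [Sc], the class is placed in the boundary of a Siegel variety. The Galois action there is through characters, so Mazur's argument does not apply to it. We proceed in three steps.

- On the interior weights of the spin representation, monodromy at $p$ gives an exact sequence relating two levels. We rewrite it using Hecke operators only.
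- The same sequence then makes sense on the extreme weights, where the boundary lies. It is exact there away from the reducible locus. Over a totally real field with enough units this locus has large codimension, and an acyclicity argument gives exactness everywhere.
- We take this field to be cyclic of degree $l$, and descend to $\mathbb Q$ by the Smith theory of Treumann and Venkatesh [TV].

The use of units to shrink a reducible locus comes from Skinner and Wiles [SW], and our auxiliary primes imitate those of Taylor and Wiles. Twisting and degree shifting in the boundary come from [Sc] and [ACC+].

## 1. Monodromy modulo $l$ and parahoric levels

Throughout, $n\ge3$, $l>2n+1$, and $p$ is a prime with $l\nmid|GL_n(\mathbb F_p)|$. Let $\mathcal O$ be the ring of integers of a sufficiently large finite extension of $\mathbb Q_l$, with uniformizer $\varpi$ and residue field $k$.

### 1.1. Reminders on Iwahori–Hecke modules

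Let $\mathcal H$ be the Iwahori–Hecke algebra of a split group over $\mathbb Q_p$. Let $\mathcal A$ be its Bernstein subalgebra, with basis $\theta_\lambda$. For a simple reflection $s$ with coroot $\alpha$, the element $\Phi_s=T_s(1-\theta_{-\alpha})-(p-1)$ satisfies
$$\Phi_s\theta_\lambda=\theta_{s\lambda}\Phi_s,\qquad \Phi_s^2=(p-\theta_\alpha)(p-\theta_{-\alpha}).$$
A character $t:\mathcal A\to k$ is an *exponent* of a module $M$ if $M_t\ne0$.

For $GL_n$ we write $t=(t_1,\dots,t_n)$. A partition $\underline m$ of $n$ divides $\{1,\dots,n\}$ into consecutive blocks. It defines a parahoric subgroup and an idempotent $e_{\underline m}\in\mathcal H$. We write $\underline m^*$ for the conjugate partition and $\le$ for the dominance order.

Let $\Sigma\subset k^\times$ have $n$ elements. A *link* is a pair $\{\alpha,p\alpha\}\subset\Sigma$. Since $p$ has order greater than $n$ modulo $l$, the links form disjoint paths. A link is *ascending* in an ordering of $\Sigma$ if $\alpha$ precedes $p\alpha$, as it does for the Steinberg representation.

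**Lemma 1.1.1.** *Let $M$ be a finite-dimensional $\mathcal H$-module over $k$ whose exponents are orderings of $\Sigma$.*

1. *Whether an ordering is an exponent depends only on its set of ascending links. Without changing this set, one can make the two ends of any given link adjacent.*
2. *$e_{\underline m}M\ne0$ if and only if some exponent has no ascending link inside a block.*
3. *If $\underline m\le\underline m'$ and $e_{\underline m'}M\ne0$, then $e_{\underline m}M\ne0$.*

*Proof.* (1) Orderings with the same ascending links differ by exchanges of adjacent unlinked entries, for which $\Phi_s$ is invertible. For the second assertion, contract the link and order the resulting oriented forest.

(2) Put $c=\prod(p\theta_i-\theta_j)/(\theta_i-\theta_j)$, over $i<j$ in the same block. Thus $c(t)\neq0$ exactly when $t$ has no ascending link inside a block. By Macdonald's formula, up to a unit, the component of $e_{\underline m}$ from $M_t$ to itself is $c$, and
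$$e_{\underline m}fe_{\underline m}=\sum_{w\in W_{\underline m}}w(fc)\,e_{\underline m}\qquad(f\in\mathcal A).$$
The first formula gives sufficiency. Each $W_{\underline m}$-orbit contains a $t$ with $c(t)\ne0$. Taking $f$ to be a projector onto $M_t$ with $f(t)=1$, vanishing on the rest of the orbit, gives necessity.

(3) This is Young's rule for the finite Hecke algebra, which is semisimple. ∎

### 1.2. Galois representations attached to eigenclasses

Let $N$ be divisible by $l$ and prime to $p$, and let $V$ be a finite-dimensional representation of $GL_n(\mathbb Z/N)$ over $k$. By Shapiro's lemma, $V$ accounts for an arbitrary weight, character and level away from $p$. Let $\Gamma_{\underline m}\subset GL_n(\mathbb Z)$ be the preimage of the standard parabolic of $GL_n(\mathbb F_p)$ of type $\underline m$.

A representation $\bar r:\mathrm{Gal}_{\mathbb Q}\to GL_n(k)$ *occurs in level $\underline m$* if $H^*(\Gamma_{\underline m},V)$ contains an eigenclass whose adelic Hecke eigenvalues satisfy
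$$\det(X-\bar r(\mathrm{Frob}_q))=\sum_i(-1)^iq^{i(i-1)/2}a_{q,i}X^{n-i}$$
for almost all $q$. Frobenius elements are geometric.

As in [CS], $\bar r$ is *generic* if at some unramified prime $q\ne l$ its Frobenius eigenvalues satisfy $\alpha_i\ne q\alpha_j$ for $i\ne j$. This holds, for example, if its image contains $SL_n(\mathbb F_l)$.

Fix a Frobenius lift $\varphi$ at $p$ and a lift $\tau$ of a generator of tame inertia.

### 1.3. Statement of the main theorem

**Theorem 1.3.1.** *Let $\bar r$ occur in some parahoric level. Assume that*

1. *$\bar r$ is absolutely irreducible and generic;*
2. *$\varphi$ has distinct eigenvalues on $\bar r$ and, if $n$ is even, on $\wedge^2\bar r$.*

*Then inertia at $p$ acts unipotently. Let $\underline d(\bar r)$ be the partition given by the Jordan blocks of $\bar r(\tau)$. Then, with the same coefficients $V$,*
$$\bar r\text{ occurs in level }\underline m\iff\underline m\le\underline d(\bar r)^*.$$

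**Corollary 1.3.2.** *Under these hypotheses, $\bar r$ occurs in $H^*(GL_n(\mathbb Z),V)$ if and only if it is unramified at $p$.*

*Remark.* For a modular form that is new at $p$, the condition $p\not\equiv1$ says that the two Frobenius eigenvalues are distinct. Hypothesis (2) is its analogue. We do not treat repeated eigenvalues, which for $n=2$ require Ribet's theorem.

## 2. Cohomology of Hilbert–Siegel varieties

### 2.1. Auxiliary data

Let $M$ be the $\bar r$-part of the cohomology at Iwahori level. The $\bar r$-part in level $\underline m$ is $e_{\underline m}M$. Let $k_0$ be a finite field containing $\sqrt p$, the eigenvalues of all elements in the image of $\bar r$, and the coordinates of the exponents of $M$.

Choose a prime $l'>2nl$ not dividing $|k_0^\times|$. By Chebotarev's theorem we can then choose:

- a character $\chi$ of order $l'$ with $\chi(p)\ne1$, whose conductor is a large prime $q_1$ that is a primitive root modulo $l$;
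- a cyclic field $F/\mathbb Q$ of degree $l$, ramified at one further large prime, in which $p$ and $l$ split.

The field $F$ is totally real, and is linearly disjoint from the field cut out by $\bar r$, $\chi$ and $\zeta_l$. Let $\sigma$ generate its Galois group.

Put $G_0=GSp_{2n}$, and let $G\subset\mathrm{Res}_{F/\mathbb Q}GSp_{2n}$ be the subgroup with rational similitude. Their Shimura varieties $X_0$ and $X$ have dimensions $d_0=n(n+1)/2$ and $d=ld_0$. The dual group $\hat G$ acts faithfully on $\mathcal V=\mathrm{spin}^{\otimes l}$, and $\hat G/\{\pm1\}=SO_{2n+1}^l\times\mathbb G_m$.

Let $\mathbb T_0$ and $\mathbb T$ be the spherical Hecke algebras of the derived groups at the good primes split in $F$. Let $\mathfrak m_0\subset\mathbb T_0$ be the maximal ideal attached to $\bar r'\oplus1\oplus\bar r'^\vee$. Here $\bar r'$ is the twist of $\bar r$ by $\chi^l$ and by a power of the cyclotomic character, fixed in Lemma 3.4.1.

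Let $\mathfrak m\subset\mathbb T$ be obtained by base change, followed by taking $l$-th roots of the Satake parameters. Its Galois representation is
$$\bar\rho=\bar s\oplus1\oplus\bar s^\vee,$$
where $\bar s$ is the inverse Frobenius twist of $\bar r'|_{\mathrm{Gal}_F}$. It is absolutely irreducible, and the eigenvalues of $\bar s(g)$ lie in $k_0^\times\chi(g)$. So the three summands have disjoint eigenvalues whenever $\chi(g)\ne1$. Moreover, there is an odd good prime $q$, split in $F$, at which no two Frobenius eigenvalues of $\bar\rho$ have ratio $q$.

The tame level of $X$ is Iwahori at $p$, principal at the other primes dividing $Nq_1$, and $G(\mathbb Z_q)$ elsewhere. We write $X_\nu$ for principal level $l^\nu$ at $l$, with $\nu\geq1$.

We also allow *auxiliary levels*. At finitely many places $w$, above distinct split primes congruent to $1$ modulo $l^j$, we take either the Iwahori subgroup $U_0(w)$, or the kernel $U_1(w)$ of the surjection $U_0(w)\to\mathbb Z/l^j$ given by the first diagonal entry. Put $\Delta=\prod_wU_0(w)/U_1(w)$. Everything up to Lemma 3.3.3, other than Theorem 3.3.1, is stated for these levels as well.

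### 2.2. Reminders on the cohomology

We use the following results.

**(A)** Let $\pi$ be a discrete cohomological automorphic representation of $Sp_{2n}(\mathbb A_F)$ lifting $\mathfrak m$. Its Arthur parameter is generic, because of the prime $q$ above. Hence $\pi$ is tempered and has a self-dual Galois representation of dimension $2n+1$. This representation is de Rham, with the Hodge–Tate weights prescribed by $\pi_\infty$, and matches the $L$-parameter of $\pi$ at every finite place. The semisimplified $L$-parameter is compatible with parabolic induction. See [Ar], made unconditional by [HD], together with [Ca] and [Mo].

**(B)** By [YZ], applied at $q$, we have $H^i(X,k)_{\mathfrak m}=0$ for $i<d$ and $H^i_c(X,k)_{\mathfrak m}=0$ for $i>d$. The same holds for $X_0$, $\mathfrak m_0$ and $d_0$.

**(C)** Let $q\ne l$ be any prime split in $F$, and take coefficients $\mathcal O/\varpi^j$. By [DHKZ], the cohomology of $X$ at infinite level at $q$ is $R\Gamma(\mathrm{Fl},h^*\mathcal F)$. Here $h:\mathrm{Fl}\to\mathrm{Bun}_G$ is the Beauville–Laszlo map on the Hodge–Tate flag variety, and $\mathcal F$ is a sheaf on $\mathrm{Bun}_G$, functorial in the data away from $q$. The identification respects $G(\mathbb Q_q)$ and the Weil group.

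Up to shift and twist, this complex is a stalk of the Hecke transform $T_{\mathcal V}\mathcal F$. The spectral action of [FS] therefore makes the algebra of equivariant maps $\hat G\to\mathrm{End}(\mathcal V)$ act at hyperspecial level. The tautological map acts as $\mathrm{Frob}_q$. Scalar maps act through the Satake parameter, normalized by $q^{d/2}$. In particular, the congruence relation holds.

**Lemma 2.2.1.**

1. *For both $X$ and $X_0$, only the Siegel stratum contributes to the localized cohomology of the Borel–Serre boundary.*
2. *The map $H^i(\partial X_\nu,k)_{\mathfrak m}\to H^i(\partial X_{\nu+d},k)_{\mathfrak m}$ is zero for $i\ge d$.*
3. *$\varinjlim_\nu H^i(\partial X_\nu,k)_{\mathfrak m}=0$ for $i>d-l$.*

*Proof.* By [Sc, Chapter V], a contribution from another stratum would force $\bar\rho$ to contain $s'\oplus s'^\vee$ with $0<\dim s'<n$. This proves (1).

A component of the Siegel stratum is the classifying space of an extension of a neat congruence subgroup $\Gamma\subset GL_n(F)$ by a lattice of rank $d$. Increasing $\nu$ multiplies the lattice by $l$, which kills its cohomology in positive degrees. As $\Gamma$ has cohomological dimension less than $d$, the Hochschild–Serre filtration gives (2).

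Leopoldt's conjecture holds for $F$ by Brumer's theorem. So the positive degree cohomology of the centre of $\Gamma$ also dies in the limit. The quotient of $\Gamma$ by its centre acts freely on a symmetric space of dimension $d-l$, which gives (3). ∎

By (B) and (3), the completed cohomology localized at $\mathfrak m$ is concentrated in degree $d$. Denote it by $H$, with coefficients in $\mathcal O$. Put $\bar H=H/\varpi$ and $\mathcal N=\mathrm{Hom}(H,\mathcal O)$. Let $\Lambda$ be the Iwasawa algebra of a principal congruence subgroup at $l$, and write $(-)^*=\mathrm{Hom}_\Lambda(-,\Lambda)$.

**Proposition 2.2.2.** *We have $\mathcal N^*\simeq\mathcal N$, and $\mathrm{Ext}^i_\Lambda(\mathcal N,\Lambda)=0$ for $1\le i\le3$. In particular $\mathcal N$ is reflexive and embeds in a free module. The same holds modulo $\varpi$. At level $U_1$, the module $\mathcal N/\varpi$ is free over $k[\Delta]$, and its coinvariants are the module at level $U_0$.*

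*Proof.* By Poincaré duality [CE], $\mathrm{Ext}^i_\Lambda(\mathcal N,\Lambda)$ is the completed Borel–Moore homology in degree $d-i$. Here we use that $\mathfrak m$ is self-adjoint. By (3), this agrees with completed homology for $i\le l-2$.

The derived $\Delta$-coinvariants compute completed homology at level $U_0$, so they lie in a single degree. This gives freeness. ∎

### 2.3. Lifting to characteristic zero

Let $I^+\subset G(\mathbb Q_l)$ be the pro-$l$ Iwahori subgroup. Let $\psi$ be a character of $I^+$ that is affine generic on one factor $Sp_{2n}(\mathbb Q_l)$. An irreducible representation of that factor containing $\psi$ is simple supercuspidal. Its parameter is the sum of an irreducible representation of dimension $2n$ and a ramified quadratic character [Oi].

Call a dominant weight $\xi$ *very regular* if its $nl$ positive Hodge–Tate weights satisfy no nontrivial integer relation with coefficients below a large constant, depending only on $n$ and $l$. For such $\xi$, the space
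$$\mathrm{Hom}_{I^+}(\psi\otimes V_\xi,H\otimes\overline{\mathbb Q}_l)$$
consists of cuspidal cohomology. A *good point* $y$ is an eigensystem in one of these spaces for the spherical Hecke algebras of $G$. Write $H_y$ for its eigenspace and $\rho_y$ for the representation in (A).

The next lemma is an instance of the method of [EP].

**Lemma 2.3.1.** *An $I^+$-equivariant endomorphism of $H$ that vanishes on every $H_y$ is zero.*

*Proof.* The module $\mathcal N$ embeds in a free $\mathcal O[[I^+]]$-module. So it suffices to show that the coefficients of the very regular $V_\xi$ span a dense space of continuous functions on $I^+$.

The highest weight coefficient $f_\xi$ is multiplicative in $\xi$, and is congruent to $1$ modulo $l$ on $I^+$. For any $\xi$ and suitable $\xi'$, the weights $\xi+l^j\xi'$ are eventually very regular, and $f_{\xi+l^j\xi'}\to f_\xi$. The closed span thus contains all translates of all $f_\xi$, hence all polynomial functions. ∎

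**Lemma 2.3.2.** *We have $H_y\simeq\mathcal V^{\oplus m}$. The group $\mathrm{Gal}_F$ acts through a homomorphism to $\hat G$ that lifts the tuple of conjugates of $\rho_y$. This tuple has Zariski dense image in $SO_{2n+1}^l$.*

*Proof.* If $\rho_y$ were reducible, self-duality and the shape of $\bar\rho$ would force it to contain the trivial character. The type $\psi$ excludes this.

The constituents of $\rho_y$ under its connected monodromy group are permuted transitively. The one containing the Hodge–Tate weight $0$ is self-dual of odd dimension, so all of them contain that weight. Hence there is only one.

The connected monodromy group of the tuple is therefore semisimple. It contains the Hodge–Tate cocharacter. Semisimple subgroups form finitely many conjugacy classes, so very regularity forces it to have full rank. It is then a product of irreducible subgroups of full rank, so it is $SO_{2n+1}^l$.

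For the rest we follow Nekovář [Ne]. With the central character, the tuple defines a map to $\hat G/\{\pm1\}$. Take the Zariski closure of $\mathrm{Gal}_F$ in $\hat G/\{\pm1\}\times GL(H_y)$, and let $\mathcal G$ be its preimage in $\hat G\times GL(H_y)$. Let $P_c$ be the characteristic polynomial of $c$ on $\mathcal V$. By (C), on each component of $\mathcal G$ one of the identities $P_{\pm c}(h)=0$ holds for all $(c,h)$. On $\mathcal G^\circ$ the sign is $+$.

Thus the kernel $U$ of $\mathcal G^\circ\to\hat G$ is unipotent. Since $\mathcal V$ is minuscule, $H_y$ is a multiple of $\mathcal V$ under a Levi subgroup. The weights of $\mathrm{Lie}\,U$ lie in the root lattice. If $U\ne1$, zero is therefore one of them. This produces $(c,h)$ with $P_c$ separable and $h$ not semisimple, a contradiction.

Every component of $\mathcal G$ now contains a pair $(c,h)$ with $c$ central, and this pair centralizes $\mathcal G^\circ$. The identity on that component forces $h=\pm c$. ∎

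By (A) and Lemma 2.3.1, if $H\ne0$ then $\bar\rho$ is unipotent on inertia at $p$. Moreover, for each exponent $t$ of $H$ and each $v\mid p$, the elements $1$ and $t_{v,i}^{\pm1}$ are the eigenvalues of $\bar\rho(\varphi)$. Call $t$ *positive* if all $t_{v,i}$ lie in $k_0^\times\chi(p)$.

The weights of $\mathcal V$ are indexed by the families $S=(S_v)_{v\mid p}$ of subsets of $\{1,\dots,n\}$. The corresponding Bernstein elements are
$$\theta_S=\theta_\emptyset\prod_v\prod_{i\in S_v}\theta_{v,i}.$$
We call $(|S_v|)_v$ the *multidegree* of $S$, and its sum the *degree*. For positive $t$, the value $\theta_S(t)$ determines the degree. The degrees $0$ and $nl$ are called *extreme*.

**Lemma 2.3.3.** *If $t$ is positive and $S,S'$ have different multidegrees, then $\theta_S-\theta_{S'}$ is injective on $\mathcal N_t$.*

*Proof.* Otherwise its cokernel has positive $\Lambda$-rank. Fix a regular weight $\xi$. By Harris's growth theorem [Har], its kernel on $H^d(X_\nu,V_\xi^\vee)_{\mathfrak m,t}$ has dimension bounded below by a positive multiple of the volume, for large $\nu$. Boundary cohomology is negligible compared with the volume. So a positive proportion of cusp forms contribute to this kernel.

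By (A), their parameters above $p$ have the form
$$1\oplus\bigoplus_j(z_j\oplus z_j^{-1})\otimes\mathrm{Sym}^{m_j-1},\qquad|z_j|=1,$$
where the summands with $z_j$ lift $\bar s$. As the multidegrees differ, the equality $\theta_S=\theta_{S'}$ imposes one of finitely many nontrivial monomial equations on the $z_j$. These equations define a compact set of infinitesimal characters of Plancherel measure zero. This contradicts Plancherel equidistribution in the level aspect [ST, §9]. ∎

### 2.4. An action of the orthogonal Lie algebra

Let $\mathbf T$ be the closure of $\mathbb T$ in $\mathrm{End}(H)$. It is a complete Noetherian local ring, and it embeds in $\prod_y\overline{\mathbb Q}_l$. The representation $\rho=(\rho_y)_y$ has traces in $\mathbf T$. Let $v$ be the place of $F$ defined by our decomposition group at $p$.

Diagonalize $\rho(\varphi)$ in a hyperbolic basis indexed by $-n,\dots,n$, the positive indices corresponding to $\bar s$. Its eigenvalues are residually distinct. So the $\mathbf T$-span $E$ of $\rho(\mathrm{Gal}_F)$ is a generalized matrix algebra $(E_{ij})$ in the sense of [BC], with $E_{ii}=\mathbf T$ and $E_{ij}=E_{-j,-i}$. Since $\bar s$ is irreducible, we may rescale so that $E_{ij}=\mathbf T$ for $i,j>0$. Put
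$$\mathfrak i=E_{1,-2}E_{-2,1},\qquad\mathfrak j=\mathfrak i+E_{10}E_{01}.$$
Then $\mathfrak j^2\subset\mathfrak i$, because $E_{10}^2\subset E_{1,-2}$ and $E_{01}^2\subset E_{-2,1}$. Modulo $\mathfrak j$, the positive diagonal block of $\rho$ is a representation lifting $\bar s$. Let $\delta$ be its determinant.

A link among the eigenvalues of $\bar s(\varphi)$ determines the entry $x\in\mathbf T$ of $\rho(\tau)$ going from the eigenline of $p\alpha$ to that of $\alpha$. Call the link *active* if $x$ is a unit. The maximal chains of active links are the Jordan blocks of $\bar r(\tau)$.

**Proposition 2.4.1.** *The Lie algebra $\mathfrak g$ of skew-adjoint elements of $E$ acts on $H$. On each $H_y$ it acts through the spin factor attached to $v$.*

*Proof.* The $\mathbf T$-module $\mathfrak g$ is spanned by the elements $\rho(g)-\rho(g)^{-1}$. Consider the equivariant map sending $c\in\hat G$ to the action of $c_v-c_v^{-1}\in\mathfrak{so}_{2n+1}$ on the chosen spin factor. By (C), it defines an operator on $H$ for each good split prime $q$.

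Suppose that the eigenvalues of $\mathrm{Frob}_q$ on $\mathcal V$ at $y$ have distinct squares. By Lagrange interpolation, the operator is then a polynomial in $\mathrm{Frob}_q$ on $H_y$, and has the required value for $g=\mathrm{Frob}_q$.

For finitely many $y$ at a time, such Frobenius elements are dense in $\mathrm{Gal}_F$, by Lemma 2.3.2. Compactness of $\mathrm{End}_{I^+}(H)$ then gives an operator for every $g$, with the required value at every $y$. Lemma 2.3.1 shows that these operators satisfy the relations of $\mathfrak g$. ∎

This action commutes with $\mathcal H$ and $\Delta$, again by Lemma 2.3.1. The algebra $\mathfrak g$ contains $\mathfrak{gl}_n(\mathbf T)$. So $H$ splits into weight spaces, indexed by subsets $\omega$ of the eigenvalues of $\bar s(\varphi)$. Root vectors identify weight spaces with the same $|\omega|$.

## 3. Proof of the main theorem

### 3.1. The Bruhat filtration

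Apply (C) at $p$. For a standard parabolic $Q=LU$, the $Q$-orbits $O\subset\mathrm{Fl}$ filter the Jacquet module. Each orbit is an affine bundle over a flag variety $\mathrm{Fl}_O$ of $L$, which maps to $\mathrm{Bun}_L$.

**Lemma 3.1.1.** *Up to shift and twist, the graded piece attached to $O$ is the cohomology of $\mathrm{Fl}_O$ with coefficients in a sheaf pulled back from $\mathrm{Bun}_L$. This is functorial in $\mathcal F$, and equivariant for $L(\mathbb Q_p)$ and the Weil group.*

*Proof.* A point of $O$ modifies the trivial $Q$-bundle. This gives a map
$$[O/U(\mathbb Q_p)]\longrightarrow\mathrm{Fl}_O\times_{\mathrm{Bun}_L}\mathrm{Bun}_Q.$$
A $Q$-bundle with trivial $L$-quotient is pro-étale locally trivial. So a fibre of this map consists of the modifications of the inverse type that induce a prescribed modification of $L$-bundles. This is an affine space. The projection formula and base change give the assertion, the sheaf being the constant term of $\mathcal F$. ∎

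For the Borel subgroup this is the minuscule case of Hamann's filtration [Ham]. The cells are indexed by the weights $S$, and the Weil group acts on a graded piece through the torus, by class field theory. On Iwahori invariants, inertia acts trivially and
$$\varphi=p^{d/2}\theta_S.\tag{1}$$
The normalization can be read from the constant sheaf.

For positive $t$, the eigenvalues of $\varphi$ thus split $H_t$ by degree. Let $H^\omega_t$ be the part of degree $|\omega|$ in the $\omega$-weight space of $\mathfrak g$. It corresponds to a weight $S$ that is empty away from $v$.

Put $\kappa=n-1$ if $n$ is odd, and $\kappa=2$ if $n$ is even. Then $\kappa$ is even, $0<\kappa<n$, and $\varphi$ has distinct eigenvalues on $\wedge^\kappa\bar s$.

**Proposition 3.1.2.** *If $|\omega|=\kappa$, the completed and localized graded piece of the corresponding cell is $H_t^\omega[-d]$.*

*Proof.* The orbits of the Siegel parabolic are indexed by multidegrees, and the closure order is the product order. Orbits of the same degree are therefore incomparable. Since $\varphi$ separates degrees, the filtration by these orbits splits, and each piece lies in cohomological degree $d$. In the piece of multidegree $\kappa$ at $v$ and $0$ elsewhere, $\varphi$ separates all the cells.

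It remains to compare this splitting with the one defined by $\mathfrak g$. At a good point, (A) shows that $\varphi$ acts on the weight $S$ by $c\theta_S$, for a scalar $c$. Comparing extreme degrees with (1) gives $c=p^{d/2}$.

So, in both splittings, the piece in question and its complement are killed by the corresponding products of the $\varphi-p^{d/2}\theta_S$. The resultant of these two polynomials is injective on $\mathcal N_t$, by Lemma 2.3.3. Hence the two projectors agree. ∎

### 3.2. An exact sequence in the interior weights

Let $t$ be positive with $t_{v,i+1}=pt_{v,i}$. Let $s$ exchange these two entries, and let $x\in\mathbf T$ be attached to this link. Write $b$ and $a$ for $\Phi_s$ in its two directions, and consider
$$0\longrightarrow\bar H^\omega_{st}\xrightarrow{\ b\ }\bar H^\omega_t\xrightarrow{\ x\ }\bar H^\omega_t\xrightarrow{\ a\ }\bar H^\omega_{st}\longrightarrow0.\tag{2}$$
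This is a complex. Indeed, at a good point with $x\ne0$ the link lies in a Steinberg segment, so $st$ is not an exponent there.

**Proposition 3.2.1.** *The complex (2) is exact if $|\omega|=\kappa$.*

*Proof.* Choose a cell as in Proposition 3.1.2 whose weight contains exactly one end of the link. With its transform by $s$, it forms one orbit of the parabolic attached to $s$. The Levi subgroup is $GL_2$ times a torus, and $\mathrm{Fl}_O=\mathbb P^1$.

Let $Y$ be the Iwahori invariants of this graded piece, with coefficients $k$, completed, and localized at $\mathfrak m$ and $\{t,st\}$. It lies in degree $d$. Drinfeld's half-plane $\Omega$ and its complement $\mathbb P^1(\mathbb Q_p)$ give a triangle
$$Y^\Omega\longrightarrow Y\longrightarrow Y^\partial.$$
Let $\alpha$ and $\beta=\alpha/p$ be the eigenvalues (1) of the closed cell at $t$ and $st$. On the open cell they are exchanged.

The complex $Y^\partial$ is parabolically induced from the stalk at infinity, and inertia acts trivially on it. Its $\alpha$-part is induced from $t$, so $b$ is bijective there. Its $\beta$-part is induced from $st$, so $a$ is bijective there.

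On $\Omega$ the sheaf comes from a complex of representations of $D^\times$, where $D$ is the quaternion division algebra over $\mathbb Q_p$. The group $\mathcal O_D^\times$ has pro-order prime to $l$. It acts trivially on the cohomology of the Lubin–Tate space at Iwahori level, which is a union of annuli. By the Faltings isomorphism, only its invariants contribute. So
$$Y^\Omega=R\Gamma_c(\Omega,k)^{\mathrm{Iw}}\otimes Z,$$
with $SL_2(\mathbb Q_p)$ and inertia acting trivially on $Z$.

Now $H^1_c(\Omega)$ is the Steinberg representation and $H^2_c(\Omega)=k(-1)$. Thus $Y^\Omega_{st}[1]\simeq Y^\Omega_t$, these two complexes having eigenvalues $\alpha$ and $\beta$. On cohomology we obtain
$$\mathrm{cone}(b\mid Y)_\alpha\simeq Y^\Omega_{st}[1]\simeq Y^\Omega_t\simeq\mathrm{fib}(a\mid Y)_\beta.$$
The left side lies in degrees $d-1,d$, and the right side in degrees $d,d+1$. So both lie in degree $d$.

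We claim that $\tau-1$ realizes the middle isomorphism. On $R\Gamma_c(\Omega,k)$ it defines a class in $\mathrm{Ext}^1_{PGL_2}(k,\mathrm{St})$. This class is nonzero: $H^1_c(\Omega/p^{\mathbb Z},k)$ surjects onto $H^1$ of the Tate curve $\mathbb G_m/p^{\mathbb Z}$, which is ramified modulo $l$. In a nonsplit extension of $k$ by $\mathrm{St}$ the map $b$ is nonzero. This proves the claim.

As inertia acts trivially on $Y^\partial$, the endomorphism $\tau-1$ lifts to a map $Y\to Y^\Omega$ extending its action on $Y^\Omega$. Apply $\mathrm{cone}(b)$ to this lift. The claim then gives an exact sequence
$$0\to Y_{st,\alpha}\xrightarrow{b}Y_{t,\alpha}\xrightarrow{\tau-1}Y_{t,\beta}\xrightarrow{a}Y_{st,\beta}\to0.$$

By Proposition 3.1.2, the middle terms are two weight spaces of $\mathfrak g$. At good points, and hence on $H$, the component of $\tau-1$ between them is $\pm x$ times the root vector that identifies them. This proves (2) for one $\omega$ of size $\kappa$, and so for all. ∎

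### 3.3. Passing to the extreme weights

**Theorem 3.3.1.** *The complex (2) is exact on the two parts of extreme degree.*

We treat degree $0$. The other case follows by replacing each $S$ with its complement throughout.

**Lemma 3.3.2.** *For $\omega=\emptyset$, the cohomology of (2) is killed by $\mathfrak i^{\kappa/2}$.*

*Proof.* Divide a set $\omega'$ of size $\kappa$ into pairs. The algebra $\mathfrak g$ contains the root vectors for $\pm(e_i+e_j)$, with coefficients in $E_{1,-2}$ and $E_{-2,1}$. Their products give maps $H^\emptyset\to H^{\omega'}\to H^\emptyset$ commuting with (2). Up to sign, the composites are multiplication by generators of $\mathfrak i^{\kappa/2}$. They factor through an exact complex. ∎

For $\mu>0$, let $\mathfrak a\subset\mathbf T$ be generated by $\varpi$ and the elements $\mathrm{tr}\,\rho(gh)-\mathrm{tr}\,\rho(h)$. Here $h\in\mathrm{Gal}_F$, and $g$ lies in the $\mu$-th upper ramification group at a place above $l$.

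**Lemma 3.3.3.** *Fix $\nu$. There are $\mu$ and $e$, independent of the auxiliary level, such that $\mathfrak a^e$ kills $H^*(X_\nu,k)_{\mathfrak m}$.*

*Proof.* By (B), the interior cohomology in degree $d$ is a quotient of a lattice of discrete automorphic forms. At bounded level at $l$, their local components lie in finitely many Bernstein components. By (A), their Galois representations become semistable over a fixed extension, with bounded weights.

The theorem of Caruso and Liu [CL] gives one $\mu$ whose ramification groups act trivially modulo $l$ on every lattice in a sum of such representations. Apply it to the lattice spanned, over the Hecke algebra, by the image of $\mathrm{Gal}_F$. It shows that $\mathfrak a$ kills interior cohomology, in any prescribed finite range of levels at $l$.

Write $K_\nu$ for the principal congruence subgroup, so that $H^{d+i}(X_\nu,k)_{\mathfrak m}=H^i(K_\nu,\bar H)$. By Lemma 2.2.1(2), the group for $i=0$ embeds in interior cohomology at level $\nu+d$. For $i>0$, it restricts to zero at that level. In that case it is filtered by subquotients of
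$$H^{i-i'}(K_\nu/K_{\nu+d},H^{i'}(K_{\nu+d},\bar H)),\qquad i'<i.$$
Induction on $i\le d$ concludes. ∎

**Lemma 3.3.4.** *Fix $\mu$. There is an $e$ with the following property. For each $j$ there is an auxiliary level with $\Delta=(\mathbb Z/l^j)^4$, whose generators satisfy $(\gamma_i-1)^e\in(\mathfrak a+\mathfrak i)\mathbf T[\Delta]$ as operators on $H$.*

*Proof.* Choose units $u_1,\dots,u_4$ of $F$ that are independent modulo $l$-th powers. By Kummer theory, choose auxiliary places $w_i$ with $\chi(w_i)\ne1$, such that $u_i$ is not an $l$-th power at $w_i$, while the other three units are $l^j$-th powers there. Let $\gamma_i$ be the image of $u_i$ in the factor of $\Delta$ at $w_i$.

At $w_i$, Frobenius separates the three blocks of $\bar\rho$. Let $c_i\in\mathbf T$ be the value at $u_i$ of the determinant of the local summand lifting $\bar s$. By Hensel's lemma, $c_i\equiv\delta_{w_i}(u_i)$ modulo $\mathfrak j$.

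A representation with $U_1(w_i)$-fixed vectors lies in a principal series with inertial character $(\psi',1,\dots,1)$, where $\psi'$ is the character by which $\Delta$ acts. By (A) and Lemma 2.3.1,
$$c_i+c_i^{-1}=\gamma_i+\gamma_i^{-1}.$$
For the same reason, $\delta_{w_i}$ is trivial on the other three units.

Modulo $\mathfrak a+\mathfrak j$, the character $\delta$ has bounded conductor above $l$. It has bounded order on the units at the other fixed bad places. Global reciprocity for $u_i$ therefore gives $c_i^{l^m}\equiv1$, with $m$ independent of $j$. Since $(\gamma_i-1)^2$ is a unit multiple of $(c_i-1)^2$, and $\mathfrak j^2\subset\mathfrak i$, the lemma follows. ∎

*Proof of Theorem 3.3.1.* Let $C$ be the Pontryagin dual of (2), placed in degrees $0,\dots,3$. Here Iwasawa algebras have coefficients $k$. By Proposition 2.2.2, the map
$$\epsilon:C\longrightarrow R\mathrm{Hom}_\Lambda(C^*,\Lambda)$$
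is injective on cohomology. We show that it is zero on cohomology. By passing to the limit, it suffices to show this after taking derived coinvariants under $K_\nu$, for each $\nu$.

Fix $\nu$, put $\Lambda=k[[K_\nu]]$, and choose $\mu$ by Lemma 3.3.3. At the $j$-th auxiliary level of Lemma 3.3.4 we get a map
$$\epsilon_j:B_j=k\otimes^L_\Lambda C_j\longrightarrow A_j=R\mathrm{Hom}_\Lambda(C_j^*,k).$$
These are perfect complexes over $k[\Delta]=k[z_1,\dots,z_4]/(z_i^{l^j})$, where $z_i=\gamma_i-1$. We may represent $B_j$ by free modules in degrees $\le3$, and $A_j$ by free modules in degrees $\ge0$.

The terms of $C_j$ and $C_j^*$ are free over $k[\Delta]$, so $\epsilon_j$ reduces to the corresponding map at level $U_0$. That map contains the original one as a direct summand, because the index of $U_0(w)$ is congruent to $2^nn!$ modulo $l$.

By Lemmas 3.3.2–3.3.4, a fixed power of each $z_i$ kills the cohomology of $B_j$. This cohomology lies in a bounded range of degrees, so a fixed power $z_i^e$ is null-homotopic. The same is then true on $Q_j=\mathrm{Hom}(B_j,A_j)$, which lies in degrees $\ge-3$.

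Choose a nonprincipal ultrafilter $\mathcal U$ and put
$$Q_\infty=\varprojlim_r\ \prod_{\mathcal U}Q_j/(z_1^r,\dots,z_4^r).$$
This is a complex of flat $k[[z_1,\dots,z_4]]$-modules in degrees $\ge-3$, on which each $z_i^e$ is null-homotopic. It therefore equals its local cohomology at the maximal ideal. Local cohomology of a flat module lies in degree $4$, so $Q_\infty$ has cohomology only in degrees $\ge1$.

The $0$-cocycle $(\epsilon_j)$ is thus a coboundary. Reducing modulo the maximal ideal proves the assertion. ∎

### 3.4. Descent to $\mathbb Q$

On $X_0$ we use the Siegel level $\Gamma_0(N)$, principal level at $q_1$ and Iwahori level at $p$. Write $\mathcal H_0$ for the Iwahori–Hecke algebra of $G_0$.

**Lemma 3.4.1.** *There are a coefficient system $\tilde V$ of level $N$ and a morphism $R\Gamma(\partial X_0,\tilde V)_{\mathfrak m_0}\to Z$, in the derived category of $\mathcal H_0\otimes\mathbb T_0$-modules, such that:*

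1. *$H^*(Z)$ is parabolically induced from a twist of $M$;*
2. *$H^*(X_0,\tilde V)_{\mathfrak m_0}\to H^*(Z)$ is a split surjection of $\mathcal H_0$-modules.*

*Proof.* Restrict to the part of the Siegel stratum given by the identity cosets at $Nq_1$. Its cohomology is induced from that of a torus bundle of rank $d_0$ over the space for $GL_n\times\mathbb G_m$. Inflate $V$ to $\Gamma_0(N)$, and twist it so that integration along the fibres lands in cohomology with coefficients $V$. This defines $\tilde V$.

Now integrate along the fibres, and project onto the summand that is the twist by $\chi^l$ of the cohomology unramified at $q_1$. This is possible because $l\nmid|GL_n(\mathbb F_{q_1})|$. The Satake transform takes the twisted eigensystem of $\bar r$ to $\mathfrak m_0$; this fixes the cyclotomic twist in §2.1. No other eigensystem of this summand maps to $\mathfrak m_0$, as inertia at $q_1$ shows. We obtain $Z$ and (1).

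The torus bundle has a section, and unipotent elements at $p$ act trivially on its cohomology. So pullback is split injective, equivariantly at $p$. By Poincaré duality, fibre integration is split surjective.

Finally, $M$ vanishes in degree $0$, since $\bar r$ is irreducible. So $H^*(Z)$ lies in degrees greater than $d_0$. In those degrees, restriction to the boundary is an isomorphism by (B). ∎

Call an exponent for $G_0$ *positive* if its coordinates lie in $k_0^\times\chi(p)^l$. By the geometric lemma, the positive exponents of $H^*(Z)$ are exactly the twisted exponents of $M$.

**Lemma 3.4.2.** *For positive $t$, the eigenvalues of $\varphi$ on $H^*(\partial X,k)_{\mathfrak m,t}$ have extreme degree.*

*Proof.* By Lemma 2.2.1(1), this cohomology comes from the zero-dimensional cusps. By Pink's theorem [Pi], it is filtered by pieces induced from the cohomology of the Siegel Levi subgroup. On each piece, Galois acts up to a Tate twist by the reciprocity law of the factor $\mathbb G_m$. So, up to a power of $\sqrt p$, the eigenvalue is $\theta_\emptyset(t')$ or $\theta_{\mathrm{full}}(t')$, for an exponent $t'$ of the inducing representation.

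The central character of the $GL_n$-factor is a cyclotomic twist of $\det\bar s^{\pm1}$. The ratio of these two values therefore lies in $k_0^\times\chi(p)^{\pm nl}$. Since $t'$ is Weyl conjugate to $t$, they are the two extreme values $\theta_S(t)$. ∎

For $X$ we now take the level at $N$ generated by that of $X_0$ and the principal congruence subgroup. The system $\tilde V$ extends by inflation, with $\sigma$ acting trivially on its fibre. For a complex with an action of $\sigma$, put
$$\Theta(C)=H^*(\langle\sigma\rangle,C)[u^{-1}],$$
where $u$ is the periodicity class. This functor has long exact sequences and kills induced modules. For a module $Y$ built from $\bar H$, we write $\Theta(Y)$ for its value on the derived invariants of $Y\otimes\tilde V$ under the level group.

We recall the results of [TV, §§4–5]. The variety $X_0$ is a union of components of $X^\sigma$. Restriction makes $H^*(X_0,\tilde V)\otimes\Theta(k)$ a direct summand of $\Theta(R\Gamma(X,\tilde V))$. This summand is stable under $\sigma$-invariant Hecke operators, which act on it through the Brauer homomorphism $\mathrm{Br}$, given by restriction of functions.

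Under $\mathrm{Br}$, the ideal $\mathfrak m$ corresponds to $\mathfrak m_0$. An exponent $t_0$ for $G_0$ corresponds to a $\sigma$-invariant exponent $t$, with $t_{v,i}=t_{0,i}^{1/l}$ at every $v$. In particular $H\ne0$. By §2.3, inertia at $p$ is unipotent on $\bar r$, and up to a common twist the exponents of $M$ are orderings of the eigenvalues of $\bar r(\varphi)$.

**Lemma 3.4.3.** *For $\eta\in\mathcal H^\sigma$, restriction extends to a $\mathbb T^\sigma$-equivariant map*
$$\Theta(\mathrm{cone}(\eta))\longrightarrow H^*(\mathrm{cone}(\mathrm{Br}\,\eta))\otimes\Theta(k).$$

*Proof.* Let $C_0$ be the cochain complex of $X_0$, and let $r$ be restriction. The cosets in the support of $\eta$ that are not fixed by $\sigma$ define a finite covering of $X_0$, on which $\sigma$ acts freely. Its cochain complex $C_1$ is killed by $\Theta$, and $r\eta-\mathrm{Br}(\eta)r$ factors through $C_1$. We obtain maps
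$$\mathrm{cone}(\eta)\longrightarrow\mathrm{cone}(C_0\oplus C_1\to C_0)\longleftarrow\mathrm{cone}(\mathrm{Br}\,\eta),$$
and the second becomes an isomorphism under $\Theta$.

At infinite level at a good prime $q$, both maps commute with $G_0(\mathbb Q_q)$. For an operator in $\mathbb T^\sigma$, the failure of equivariance therefore factors through the analogous cone on a covering with free $\sigma$-action. This too is killed by $\Theta$. ∎

**Proposition 3.4.4.** *Let $t_0$ be positive, with an ascending link in positions $i,i+1$, and let $s$ exchange these positions.*

1. *If the link is active, $st_0$ is not an exponent of $H^*(Z)$.*
2. *If it is inactive and $t_0$ is an exponent of $H^*(Z)$, then so is $st_0$.*

*Proof.* Let $t$ and $t'$ correspond to $t_0$ and $st_0$. Let $Y$ and $Y'$ be the extreme parts of $\bar H_t$ and $\bar H_{t'}$. By Lemma 3.4.1, classes in $H^*(Z)$ lift to $\Theta(\bar H)$. By Lemma 3.4.2, only the extreme part of a lift contributes to its image.

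If the link is active, $x$ is a unit. Then Theorem 3.3.1 gives $Y'=0$, which proves (1).

Suppose the link is inactive. Transporting Theorem 3.3.1 by $\sigma$ gives commuting exact sequences at all $v\mid p$. Put
$$\mathbf b=\prod_vb_v:Y'\to Y,\qquad\mathbf x=\prod_vx_v,\qquad\mathbf a=\prod_va_v:Y\to Y'.$$

Taking the image of $x_v$ preserves exactness at the other places. Hence the submodules $\ker x_v$ define a $\sigma$-stable filtration of $Y$. Its $j$-th graded piece is a direct sum indexed by the sets of $j$ places, and so is induced if $0<j<l$. Its bottom piece is $\mathbf bY'\simeq Y'$ and its top piece is $\mathbf xY$.

In the same way, the submodules $x_vY$ define a filtration with bottom piece $\mathbf xY$, top piece $Y'$, and induced pieces in between. So $\mathbf x$ induces an isomorphism
$$\Theta(Y/\mathbf bY')\simeq\Theta(\ker\mathbf a).$$
Consequently,
$$\text{if }z\in\Theta(Y)\text{ and }\mathbf az=0,\text{ the image of }z\text{ lies in }\mathbf x\,\Theta(Y/\mathbf bY').\tag{3}$$

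Assume that $st_0$ is not an exponent of $H^*(Z)$. The map $\mathrm{Br}$ is surjective on Bernstein algebras. So there is $f\in\mathcal A^\sigma$ with $f(t')\ne0$ such that $\mathrm{Br}f$ kills $H^*(Z)$. After replacing $f$ by a power, it acts as zero on $Z$ in the derived category of $\mathbb T_0$-modules.

Put $\eta=(\prod_v\Phi_{s_v})f$. The map to $Z$ extends to $\mathrm{cone}(\mathrm{Br}\,\eta)$. Since $f$ is invertible on $Y'$, the inclusion of $Y$ extends to a map $\mathrm{cone}(\mathbf b)\to\mathrm{cone}(\eta)$. By Lemma 3.4.3, the boundary map on $\Theta(Y)$ therefore factors through a $\mathbb T^\sigma$-equivariant map
$$\Theta(Y/\mathbf bY')\longrightarrow H^*(Z)\otimes\Theta(k).$$

Take $z_0\in H^*(Z)_{t_0}$, and lift it to $z\in\Theta(Y)$ using the splittings above. Then $\mathbf az=0$, because these splittings are equivariant at $p$ and $H^*(Z)_{st_0}=0$. So (3) applies to $z$.

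The element $x$ lies in the maximal ideal of $\mathbf T$, so $\mathbf x$ is a limit of norms of elements of $\mathfrak m$. The groups $\Theta(Y/\mathbf bY')$ are periodic and finite in each degree. Thus $\mathbf x$ acts on them as an element of $\mathfrak m^\sigma$.

It follows that $z_0\in\mathfrak m_0H^*(Z)$. By Nakayama's lemma $H^*(Z)_{t_0}=0$, which proves (2). ∎

### 3.5. Lowering the level

We can now prove Theorem 1.3.1. By Proposition 3.4.4 and Lemma 1.1.1(1):

- every active link is ascending in every exponent of $M$;
- any inactive ascending link can be reversed, so every ordering whose ascending links are exactly the active ones is an exponent.

Suppose that $e_{\underline m}M\ne0$. By Lemma 1.1.1(2), some exponent places the elements of each active chain in distinct blocks. The first $j$ blocks then contain at most $\sum_C\min(j,|C|)$ elements, the sum running over the chains. This says that $\underline m\le\underline d(\bar r)^*$.

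Conversely, form the $j$-th block from the $j$-th elements of the chains. The block sizes are the parts of $\underline d(\bar r)^*$, and all active links are ascending. The upper end of an inactive link begins a chain, so it lies in the first block. Order that block so that its links descend. Then exactly the active links ascend, and none of them lies inside a block.

By Lemma 1.1.1(2), $\bar r$ occurs in level $\underline d(\bar r)^*$. By Lemma 1.1.1(3), it occurs in every smaller level. ∎
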